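\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rp}{\rho_\parallel}
\newcommand{\kin}{\mathrm{kin}}
\newcommand{\pot}{\mathrm{pot}}
\newcommand{\eva}[1]{\langle #1\rangle}
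\renewcommand{\Re}{\operatorname{Re}}

\title{Absence of a Fermi Surface in the Ground State of a Planar Fermi Gas with Coulomb Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exact ground states of fermions with Coulomb interaction on a torus with two long sides of length $L$. This covers the two-dimensional Coulomb gas, and the three-dimensional electron gas with the third side held fixed. For every density and every positive coupling constant we prove that the momentum distribution is H\"older continuous, uniformly in $L$, and that the quasiparticle weight decays like a power of $L$. Hence there is no Fermi surface in the thermodynamic limit, however weak the interaction. This confirms the breakdown of Fermi liquid theory predicted by Bares and Wen. The proof is non-perturbative. It combines local bounds on the ground state, the equation of motion of the plasmon, and the Pauli principle for fermions dressed with their screening clouds.
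\end{abstract}

\section{Introduction and Main Result}

Let $d\in\{2,3\}$. Let $\Lambda$ be the flat $d$-dimensional torus with two sides of length $L\ge 2\pi$ and, if $d=3$, a third side of length $2\pi$. We write $x_\parallel$ for the two long coordinates of $x\in\Lambda$, and $\Lambda^*$ for the dual lattice. This article concerns $N$ fermions on $\Lambda$ with $q\ge1$ spin states and Hamiltonian
\begin{equation}\label{eq:H}
 H_N:=\sum_{j=1}^N\tfrac12p_j^2+W,\qquad W:=g\sum_{i<j}V(x_i-x_j),\qquad
 V(x):=\frac1{|\Lambda|}\sum_{k\in\Lambda^*\setminus\{0\}}\frac{e^{ik\cdot x}}{|k|^2},
\end{equation}
acting on $\bigwedge^NL^2(\Lambda;\C^q)$. Here $p_j=-i\nabla_j$ and $g>0$. Since $-\Delta V=\delta-|\Lambda|^{-1}$, this is the Coulomb interaction with a neutralizing background. It is logarithmic for $d=2$ and has the usual $1/|x|$ singularity for $d=3$. The density, the density per unit area, and the plasma frequency are
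\[
 \rho:=N/|\Lambda|,\qquad \rp:=N/L^2,\qquad \omega:=\sqrt{g\rho}.
\]
The momentum distribution of a normalized ground state $\Psi$ is
\[
 n_\sigma(k):=\eva{\Psi,a^*_{k,\sigma}a_{k,\sigma}\Psi},\qquad k\in\Lambda^*,\quad \sigma\in\{1,\dots,q\},
\]
where $a^*_{k,\sigma}$ creates a plane wave of momentum $k$ and spin $\sigma$.

For $g=0$ the function $n_\sigma$ is a step. In a Fermi liquid the step survives the interaction, and its height is the quasiparticle weight \cite{Mig57}. Daniel and Vosko \cite{DV60} computed this height in the random phase approximation. Benedikter, Lill and Naidu \cite{BLN25} derived their formula for a trial state in the mean-field regime, which corresponds to $d=3$, $L=2\pi$, $g=(2k_{\mathrm F})^{-1}$ and Fermi momentum $k_{\mathrm F}\to\infty$. They conjectured that the ground state behaves in the same way. A discontinuity in the proper sense can only appear when the spacing of the momenta tends to zero. We therefore ask whether the exact ground state has a jump as $L\to\infty$ at fixed $\rho$ and $g$. We prove that it never does.

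\paragraph{The Fermi Surface Problem in Context}
In the mean-field regime, the random phase approximation to the ground state energy was established in \cite{BNP+21} for regular potentials, in \cite{CHN24} for the Coulomb potential, and in \cite{CL26} in two dimensions. An upper bound in the thermodynamic limit was obtained in \cite{BLPS26}. Momentum distributions were studied in \cite{BL25,BLN25,Ou25} and, for the dilute gas, in \cite{BGLL26}. These are asymptotic results in a small parameter. They do not decide whether there is a jump in infinite volume at a fixed value of that parameter.

In one dimension the interaction destroys the jump \cite{ML65,BGPS94}. In two dimensions, for weak short-range interactions, Feldman, Kn\"orrer and Trubowitz \cite{FKT04} proved that there is a jump if the Fermi curve is strongly asymmetric. For symmetric Fermi curves, Fermi liquid behaviour has been proven down to exponentially small temperatures \cite{DR00,BGM06}, below which pairing is expected \cite{KL65}. In a similar range of temperatures the half-filled Hubbard model was shown to deviate from this behaviour \cite{AMR05}.

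Bares and Wen \cite{BW93} predicted that an interaction with Fourier transform $|k|^{-s}$ destroys the Fermi liquid in $D$ extended dimensions if $s\ge 2D-2$. See also \cite{BK99} for a derivation by formal bosonization. The Coulomb interaction in the plane is the borderline case. For bosons with this interaction, Magro and Ceperley \cite{MC94} argued from an uncertainty inequality \cite{PS91} that there is no condensate. We know of no earlier proof that a translation invariant Fermi gas in more than one dimension loses its Fermi surface at arbitrarily weak coupling.

\subsection{Main Result}

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $d\in\{2,3\}$, $q\ge1$, $g>0$, $\rho>0$, and
\[
 \alpha:=c_0\min\{1,\omega/\rp\}.
\]
Then there is a constant $C$, depending only on $q,g,\rho$, such that for every $L$ with $2\le N=\rho|\Lambda|\in\N$, every normalized ground state $\Psi$ of $H_N$, and every $\sigma$,
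\begin{itemize}
\item the momentum distribution is H\"older continuous:
\begin{equation}\label{eq:holder}
 |n_\sigma(k)-n_\sigma(k')|\le C(1+|k|)\,|k-k'|^\alpha\qquad\text{for all }k,k'\in\Lambda^*;
\end{equation}
\item the quasiparticle weight vanishes: for every normalized ground state $\Psi^-$ of $H_{N-1}$ on the same torus,
\begin{equation}\label{eq:weight}
 |\eva{\Psi,a^*_{k,\sigma}\Psi^-}|\le C(1+|k|)\,L^{-\alpha}\qquad\text{for all }k\in\Lambda^*.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item By the Arzel\`a--Ascoli theorem, $n_\sigma$ converges along subsequences as $L\to\infty$, and every limit is locally H\"older continuous. So there is no jump, neither at the free Fermi surface nor anywhere else. No smallness, uniqueness or symmetry of the ground state is assumed.

\item A Gaussian approximation for the plasmons suggests the exponent $\omega/(4\pi\rp)$ at weak coupling. Our $\alpha$ has this order, but we do not obtain the constant. In the mean-field scaling $\omega/\rp\sim k_{\mathrm F}^{-2}$, so there is no conflict with a jump of height close to one on a fixed torus. The theorem does show that such a jump cannot persist when two of the three sides tend to infinity.

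\item The jump is not replaced by superconducting long-range order. Pair correlations also decay at least like a power, see Corollary~\ref{cor:pair}.

\item The theorem does not cover the limit in which all three sides tend to infinity, nor the potential $1/|x|$ in the plane. In those cases the mechanism used here is absent.
\end{enumerate}
\end{remarks}

The main work is a bound on correlations between distant wave packets. Let $D_r(z):=\{x\in\Lambda:|x_\parallel-z|\le r\}$ and $D_r:=D_r(0)$.

\begin{proposition}[Correlations of wave packets]\label{prop:main}
In the setting of Theorem~\ref{thm:main}, let $\Psi$ and $\Psi^-$ have definite total momentum. There are constants $R_0$ and $C$, depending only on $q,g,\rho$, such that the following holds for $R_0\le R\le L/100$. If $f\in H^1$ is supported in $D_R(z)$ and $\tilde f\in L^2$ vanishes on $D_{3R}(z)$, then
\begin{equation}\label{eq:packets}
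 |\eva{\Psi,a^*(f)a(\tilde f)\Psi}|\le CR^{-\alpha}\|f\|_{H^1}\|\tilde f\|_{L^2},\qquad
 |\eva{\Psi,a^*(f)\Psi^-}|\le CR^{-\alpha}\|f\|_{H^1}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every ground state is an orthogonal sum of ground states of definite total momentum. The operator $a^*_{k,\sigma}a_{k,\sigma}$ preserves the total momentum and $a^*_{k,\sigma}$ shifts it by $k$. So it suffices to treat states of definite momentum. We may also assume that $L$ is large and that $|k-k'|<1$, since otherwise the claims are trivial. Then $k-k'$ has no third component.

For \eqref{eq:weight}, cut the plane wave into boundedly many pieces by a smooth partition of unity, and apply \eqref{eq:packets} with $R=L/100$.

For \eqref{eq:holder}, let $\gamma(x-y):=\eva{\Psi,a^*_{x,\sigma}a_{y,\sigma}\Psi}$. Then $|\gamma|\le\rho$ and $n_\sigma(k)=\int e^{ik\cdot x}\gamma(x)\,\di x$. Let $R=|z|/100\ge R_0$, and let $\psi(x_\parallel)$ be supported in $D_{R/4}(z)$ with $|\nabla^m\psi|\le CR^{-m}$ for $m\le6$. We claim that
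\begin{equation}\label{eq:piece}
 \Big|\int\psi(x_\parallel)e^{ik\cdot x}\gamma(x)\,\di x\Big|\le C(1+|k|)R^{-\alpha}.
\end{equation}
Indeed, for a suitably normalized bump function $\chi$ supported in the disc of radius $1/4$, the integral equals
\[
 R^{-2}\iint\psi(x_\parallel-y_\parallel)\chi(y_\parallel/R)\,e^{ik\cdot(x-y)}\gamma(x-y)\,\di x\,\di y.
\]
Expand $\psi(x_\parallel-y_\parallel)\chi(y_\parallel/R)$ in a Fourier series on a four-dimensional box of side $2R$, and multiply by cutoffs in $x$ and $y$ that equal one on its support. This gives $\sum_{m\in\mathbb Z^4}c_m\eva{\Psi,a^*(f_m)a(\tilde f_m)\Psi}$ with $\sum_m(1+|m|)|c_m|\le C$. The functions $f_m$ and $\tilde f_m$ are supported in $D_R(z)$ and $D_R$, respectively, and satisfy $\|f_m\|_{H^1}\le C(1+|k|+|m|)$ and $\|\tilde f_m\|_{L^2}\le C$. So \eqref{eq:piece} follows from \eqref{eq:packets}.

Now take a Whitney partition of unity $1=\psi_0+\sum_{\nu\ge1}\psi_\nu$. Here $\psi_0$ is supported in $D_{200R_0}$, and the $\psi_\nu$ are as above, with boundedly many radii $R_\nu$ in each dyadic range. The contribution of $\psi_0$ to $n_\sigma(k)-n_\sigma(k')$ is at most $C|k-k'|$. If $R_\nu|k-k'|\le1$, apply \eqref{eq:piece} to $\psi_\nu(1-e^{i(k'-k)\cdot x})/(R_\nu|k-k'|)$. Otherwise apply it to $\psi_\nu$, for $k$ and $k'$ separately. The contribution of $\psi_\nu$ is thus at most $C(1+|k|)R_\nu^{-\alpha}\min\{1,R_\nu|k-k'|\}$. Summing over $\nu$ gives \eqref{eq:holder}.
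\end{proof}

The idea behind Proposition~\ref{prop:main} is that an inserted fermion must push a unit of charge out to large distances. We show that supplying this displacement by a unitary operator increases the matrix elements in \eqref{eq:packets} by a power of $R$. On the other hand, the dressed creation operators almost satisfy the canonical anticommutation relations (CAR), so the increased matrix elements are still bounded. The second step is essential, because a pointwise bound on $\gamma$ by a small power would be weaker than the decay of the free gas.

The screening cloud goes back to Bohm and Pines \cite{BP53}, and the logarithmic profile is that of McBryan and Spencer \cite{MS77}. The equation of motion in Section~\ref{sec:motion} is a quantum counterpart of the identities used for classical Coulomb gases in \cite{BBNY19,LS18}. The averaging over the position of a charge in Section~\ref{sec:prelim} adapts an argument of Lieb for classical jellium, see \cite{LRY19,Tho24}.

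Section~\ref{sec:screen} constructs the screening transformation, and Section~\ref{sec:motion} derives the equation of motion. Section~\ref{sec:prelim} proves local bounds on the ground state, which control the error terms in Section~\ref{sec:errors}. Section~\ref{sec:leading} computes the effect of the screening transformation, and Section~\ref{sec:conclusion} concludes the proof.

\section{Construction of the Screening Transformation}\label{sec:screen}

From now on $L$ is large and $\Psi$ is a normalized ground state of definite total momentum, so that expectation values are translation invariant. Let $E$ be its energy, $\HH:=H_N-E$ and $\eva{\cdot}:=\eva{\Psi,\cdot\,\Psi}$. For a function $F$ of the positions put $\|F\|_m:=\eva{|F|^m}^{1/m}$. Constants $c,C,C_m$ depend on $q,g,\rho$, locally uniformly in $\rho$. Hence every estimate proven for $\Psi$ also holds for $\Psi^-$, with $\rho$ replaced by $\rho-|\Lambda|^{-1}$.

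The domain of $H_N$ is $H^2$. We often use the localization formula, valid for real Lipschitz functions $F$ and for any Schr\"odinger operator in place of $\HH$:
\begin{equation}\label{eq:IMS}
 \eva{F\Phi,\HH F\Phi}=\Re\eva{F^2\Phi,\HH\Phi}+\tfrac12\big\||\nabla F|\Phi\big\|^2 .
\end{equation}

Let $|x|$ be the distance to the origin in $\Lambda$, let $B_r(y)$ be the corresponding balls, and put $\mu(x):=(1+|x|)^{-1}$. Large balls have volume at most $Cr^2$, so $\int\mu^3\le C$. By Newton's theorem, a radial probability density $\nu$ supported in $B_r(0)$, $r\le1$, satisfies
\begin{equation}\label{eq:newton}
 V=V*\nu+w_\nu-|\Lambda|^{-1}\!\int\! w_\nu,\qquad w_\nu\ge0,\qquad |\nabla w_\nu|\le|x|^{1-d},\qquad\|w_\nu\|_{L^2}\le C.
\end{equation}
Here $w_\nu$, the difference of the Coulomb potentials in $\R^d$ of $\delta$ and $\nu$, is supported in $B_r(0)$.

Fix a smooth radial probability density $\eta$ supported in $B_1(0)$, and let $\eta_h:=h^{-d}\eta(\cdot/h)$ for $0<h\le1$. Then
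\begin{equation}\label{eq:kernel}
 |\nabla^m(V*\eta)|\le C\mu^m\quad(m=1,2,3),\qquad|\nabla^m(V*\eta_h)|\le Ch^{-3}\mu^m\quad(m=1,2).
\end{equation}
For $d=2$ this follows by scaling from the unit torus. For $d=3$, the average of $V$ over $x_3$ is a multiple of the two-dimensional potential, and the other Fourier modes in $x_3$ are exponentially decaying Yukawa potentials.

\paragraph{Parameters.}
For $R_0\le R\le L/100$ and a small absolute constant $\delta\in(0,\frac12)$ we set
\[
 M:=R^\delta,\qquad\ell:=R/M,\qquad h:=M^{-8}.
\]
We write $X\lesssim Y$ if $X\le CM^nY$ with an absolute exponent $n$ that does not depend on $\delta$. Thus $h^{-1}\lesssim1$, $\ell^{-1}\lesssim R^{-1}$ and $\log R\lesssim1$. Only finitely many such estimates occur below. We let $n\ge4$ be the largest exponent among them and fix $\delta:=1/(n+2)$. Then
\begin{equation}\label{eq:delta}
 X\lesssim R^{-1}\quad\text{implies}\quad X\le CM^{-2}.
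\end{equation}

\paragraph{Charge and current.}
Let $\beta$ be smooth and non-increasing, with $\beta=1$ on $[0,\frac12]$ and $\beta=0$ on $[1,\infty)$. Define
\[
 \theta(x):=\frac1{2\pi\rp}\int_\ell^R\beta\big(|x_\parallel|/t\big)\frac{\di t}t,\qquad v:=\nabla\theta,\qquad\theta_0:=\frac{\log M}{2\pi\rp}.
\]
Then $\theta=\theta_0$ on $D_{\ell/2}$ and $\theta=0$ outside $D_R$. With $r=|x_\parallel|$ we have $|v|=(\beta(r/R)-\beta(r/\ell))/(2\pi\rp r)$. The numerator lies in $[0,1]$, and its integral against $\di r/r$ is $\log M$. Hence
\begin{equation}\label{eq:theta}
 \rho\int|v|^2\le\theta_0,\qquad\int\theta\le CR^2,\qquad|\nabla^m\theta|\le C\ell^{-m}\quad(1\le m\le4).
\end{equation}
We take $R_0$ so large that $h\le\frac14$, $\ell\ge2$ and $|v|\le\frac1{10}$. On Fock space we define
\[
 Q:=\sum_j\theta(x_j)-\rho\int\theta,\qquad J:=\dG(\mathsf j),\qquad\mathsf j:=\tfrac12(p\cdot v+v\cdot p),\qquad U_s:=e^{isJ}.
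\]
Let $\varphi_s$ be the flow of $v$. The unitary $U_s$ is the second quantization of $u_s:=e^{is\mathsf j}$, which acts by $u_sf=|\det\nabla\varphi_s|^{1/2}f\circ\varphi_s$. So $U_sa^*(f)=a^*(u_sf)U_s$. For a multiplication operator $F$ we have $U_s^*FU_s=F\circ\varphi_{-s}$, where the flow acts on all particles. The screening transformation is $U_1$.

\section{Equation of Motion for the Charge}\label{sec:motion}

The smeared electric field and its divergence are
\begin{equation}\label{eq:field}
 \cE_h(y):=-\sum_j\nabla(V*\eta_h)(y-x_j),\qquad\nabla\cdot\cE_h(y)=\sum_j\eta_h(y-x_j)-\rho.
\end{equation}
We write $\cE$ for the same field with $\eta$ in place of $\eta_h$. Let $\mathsf m$ be convolution with $\eta_h$. We define the \emph{regularized stress} $\Sigma:=\Sigma_\kin+\Sigma_\pot$ on Fock space by
\begin{align*}
 \Sigma_\kin&:=\dG(b_h),\qquad b_h:=p\cdot\mathsf m(\nabla^2\theta)\mathsf m\,p,\\
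 \Sigma_\pot&:=g\int\Big(\tfrac12\Delta\theta\,|\cE_h|^2-\cE_h\cdot(\nabla^2\theta)\cE_h+\cE_h\cdot\sum_j\eta_h(y-x_j)\big(v(x_j)-v(y)\big)\Big)\di y.
\end{align*}
It is bounded and self-adjoint on each sector of fixed particle number. The remainders are
\begin{align*}
 \cR_1&:=\dG\big(p\cdot(\nabla^2\theta)p-b_h\big),\\
 \cR_2&:=-g\sum_{i<j}\big(v(x_i)-v(x_j)\big)\cdot\nabla w_{\eta_h*\eta_h}(x_i-x_j),\\
 \cR_3&:=-\sum_j\big(\tfrac14\Delta^2\theta+\omega^2(\eta_h*\theta-\theta)\big)(x_j).
\end{align*}

\begin{lemma}[Equation of motion]\label{lem:motion}
With $\cR:=\cR_1+\cR_2+\cR_3$ we have
\begin{equation}\label{eq:motion}
 (\omega Q+iJ)\Psi=(\HH+\omega)^{-1}(\Sigma+\cR)\Psi.
\end{equation}
\end{lemma}

\begin{proof}
We have $i[H_N,Q]=J$ and, as forms on $H^2$,
\[
 i[H_N,J]=\dG\big(p\cdot(\nabla^2\theta)p\big)-\tfrac14\sum_j\Delta^2\theta(x_j)-g\sum_{i<j}\big(v(x_i)-v(x_j)\big)\cdot\nabla V(x_i-x_j).
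\]
The last sum has at most Coulomb singularities, so the right side maps $H^2$ to $L^2$. In that sum we split $V$ by \eqref{eq:newton} with $\nu=\eta_h*\eta_h$. The term $w_\nu$ gives $\cR_2$. Since $\nabla(V*\nu)$ is odd, the smooth term gives
\begin{align*}
 g\sum_jv(x_j)\cdot(\eta_h*\cE_h)(x_j)={}&g\int\cE_h\cdot v\,(\rho+\nabla\cdot\cE_h)\\
 &+g\int\cE_h\cdot\sum_j\eta_h(y-x_j)\big(v(x_j)-v(y)\big)\,\di y.
\end{align*}
We integrate by parts, using \eqref{eq:field} and the fact that $\cE_h$ is a gradient:
\begin{align*}
 \int\cE_h\cdot v&=-Q-\sum_j(\eta_h*\theta-\theta)(x_j),\\
 \int(\cE_h\cdot v)\,\nabla\cdot\cE_h&=\int\Big(\tfrac12\Delta\theta\,|\cE_h|^2-\cE_h\cdot(\nabla^2\theta)\cE_h\Big).
\end{align*}
Therefore $i[H_N,J]=-\omega^2Q+\Sigma+\cR$. Applied to $\Psi$, the two commutator identities give $iJ\Psi=-\HH Q\Psi$ and $(\omega^2-\HH^2)Q\Psi=(\Sigma+\cR)\Psi$. Since $\HH\ge0$, we may divide by $\HH+\omega$.
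\end{proof}

\section{Preliminary Bounds}\label{sec:prelim}

We need moments of the local particle number, the electric field and the kinetic energy, uniformly in $L$. We obtain them by comparing one particle with a static charge.

\subsection{Comparison with a Static Charge}

For $y\in\Lambda$ and $e\in\{-1,0,1\}^d$ define the following functions of $x_2,\dots,x_N$:
\begin{align*}
 \phi(y)&:=\sum_{j\ge2}(V*\eta)(y-x_j),& X_e(y)&:=\phi(y)-\phi(y+e),\\
 \cM(y)&:=1+\sum_{j\ge2}\mu(y-x_j)^3,& \cY(y)&:=\cM(y)+\sum_e\big(X_e(y)\big)_+ .
\end{align*}
Let $K_y:=H_{N-1}+g\phi(y)$ act on the antisymmetric functions of the particles $2,\dots,N$. By translation invariance, its lowest eigenvalue $E^\circ$ does not depend on $y$.

\begin{lemma}[Static charge]\label{lem:static}
We have $|\nabla\phi|+|\nabla^2\phi|\le C\cY(y)$ on $B_3(y)$. Moreover,
\begin{equation}\label{eq:static}
 X(y)\le C(K_y-E^\circ+1)\qquad\text{for }X=\cM\text{ and for every }X=X_e.
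\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:kernel}, $|\nabla^3\phi|\le C\cM(y)$ on $B_3(y)$. Hence
\[
 -X_e(y)=e\cdot\nabla\phi(y)+\tfrac12e\cdot\nabla^2\phi(y)e+O(\cM(y)).
\]
On summing over $e$, the linear terms cancel and the quadratic terms give a multiple of $\Delta\phi(y)$. The equation for $V$ shows that $|\Delta\phi(y)|\le C\cM(y)$. So $|\sum_eX_e|\le C\cM$, and therefore $\sum_e|X_e|\le C\cY$. A vector and a symmetric matrix are determined by the values of the above polynomial at all $e$. This bounds $\nabla\phi(y)$ and $\nabla^2\phi(y)$, and the bound on $\nabla^3\phi$ extends the estimate to $B_3(y)$.

For $X_e$, inequality \eqref{eq:static} follows from $gX_e(y)=K_y-K_{y+e}\le K_y-E^\circ$. For $\cM$, let $G_t$ be the kernel of $e^{t\Delta}$ on $\Lambda$. Then
\begin{equation}\label{eq:heat}
 V-V*G_t=\int_0^tG_{t'}\,\di t'-\frac t{|\Lambda|}.
\end{equation}
We have $G_t\ge0$, and $G_t(x)\ge c/t$ if $t\ge\frac12$ and $|x|^2\le8t$. So for $r\ge1$,
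\[
 K_y-E^\circ\ \ge\ K_y-\int G_{r^2}(y')K_{y+y'}\,\di y'\ \ge\ c\,\#\{j\ge2:|x_j-y|\le r\}-Cr^2.
\]
Multiply by $r^{-3}$ and sum over $r=1,2,4,\dots$
\end{proof}

Let $\cH_1$ be the space of $N$-particle wave functions that are antisymmetric in the particles $2,\dots,N$ only. The operator $\HH$ also acts on $\cH_1$, where it need not be non-negative.

\begin{lemma}[Moments]\label{lem:moments}
Let either $y=0$ and $\mathsf H=K_0-E^\circ$, or $y=x_1$ and $\mathsf H=\HH$ on $\cH_1$. Suppose that $X(y)\le C(\mathsf H+C)$ for $X=\cM$ and every $X=X_e$. Then every normalized $\Phi$ with $\mathsf H\Phi=0$ satisfies $\|\cY(y)^m\Phi\|\le C_m$ for all $m$.
\end{lemma}

\begin{proof}
By \eqref{eq:kernel} and Lemma~\ref{lem:static}, the gradient of $X(y)$ with respect to all positions satisfies $|\nabla X|\le C\cY$. This includes the derivative in $x_1$ when $y=x_1$. Test the hypothesis with $X_+^m\Phi$, $m\ge1$, and use \eqref{eq:IMS}. This gives
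\[
 \eva{\Phi,X_+^{2m+1}\Phi}\le C_m\eva{\Phi,\cY^{2m}\Phi}.
\]
Summing over the finitely many $X$ yields $\eva{\Phi,\cY^{2m+1}\Phi}\le C_m\eva{\Phi,\cY^{2m}\Phi}$. Both sides are finite, since $\cY$ is a bounded function at fixed $N$. H\"older's inequality gives the claim.
\end{proof}

\begin{lemma}[One-particle inequality]\label{lem:one}
There are constants $C,C_0$ such that on $\cH_1$
\begin{equation}\label{eq:one}
 p_1^2+X(x_1)\le C(\HH+C_0)\qquad\text{for }X=\cM\text{ and for every }X=X_e.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:newton}, $H_N\ge\frac12p_1^2+K_{x_1}-C$ on $\cH_1$. In view of \eqref{eq:static} it suffices to show that $E\le E^\circ+C$.

Let $\Xi$ be a normalized ground state of $K_0$. By Lemmas~\ref{lem:static} and~\ref{lem:moments}, $\|\cY(0)\Xi\|\le C$. In particular, the expected number of particles in $B:=B_1(0)$ is bounded. So among the first $C$ members of a fixed orthonormal sequence in $C_c^\infty(B;\C^q)$ there is an $f$ with $\|a(f)\Xi\|^2\le\frac12$. The fermionic trial state $\Phi:=a^*(f)\Xi$ then satisfies $\|\Phi\|^2\ge\frac12$. Put
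\[
 \Theta:=(H_N-E^\circ)(f\otimes\Xi)=\Big(\tfrac12p_1^2+g\sum_{j\ge2}V(x_1-x_j)-g\phi(0)\Big)f\otimes\Xi.
\]
By \eqref{eq:newton} and Lemma~\ref{lem:static}, $\|\Theta\|\le C\|\cY(0)\Xi\|\le C$. The vector $\Phi$ is $\sqrt N$ times the antisymmetrization of $f\otimes\Xi$, and $\Theta$ is supported in $\{x_1\in B\}$. With $\cN_B$ the number of particles in $B$, we get
\[
 \eva{\Phi,(H_N-E^\circ)\Phi}=\sqrt N\eva{\Phi,\Theta}\le\eva{\Phi,\cN_B\Phi}^{1/2}\|\Theta\|\le C\eva{\Xi,(\cN_B+1)\Xi}^{1/2}\le C.\qedhere
\]
\end{proof}

\subsection{Local Bounds on the Ground State}

\begin{proposition}[Local bounds]\label{prop:local}
For all $m\in\N$, all $y\in\Lambda$ and all functions $\kappa$ on $\Lambda$,
\begin{gather}
 \|\cY(x_1)^m\Psi\|+\|\cM(x_1)^mp_1\Psi\|+\|p_1^2\Psi\|\le C_m,\label{eq:local1}\\
 \|\cE(y)\|_m\le C_m,\qquad\Big\|\sum_j\kappa(x_j)\Big\|_m\le C_m\int\sup_{B_1(y')}|\kappa|\;\di y'.\label{eq:local2}
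\end{gather}
\end{proposition}

\begin{proof}
The first term in \eqref{eq:local1} is bounded by Lemmas~\ref{lem:moments} and~\ref{lem:one}. For the second, test \eqref{eq:one} with $\cM(x_1)^m\Psi$, and use \eqref{eq:IMS} and $|\nabla\cM|\le C\cM$.

For the third, let $S_\xi$ translate $x_1$ by $\xi$. Since $\HH\Psi=0$,
\[
 \eva{(S_\xi-1)\Psi,\HH(S_\xi-1)\Psi}=\eva{S_\xi^*WS_\xi-W}.
\]
By \eqref{eq:heat}, the average of the right side against $G_t(\xi)\di\xi$ is at most $g\rho t$. Testing \eqref{eq:one} with $(S_\xi-1)\Psi$ and averaging therefore gives
\[
 \eva{p_1^2(1-e^{-tp_1^2})}\le Ct+C\eva{1-e^{-tp_1^2}}\le Ct.
\]
Divide by $t$ and let $t\to0$.

To prove \eqref{eq:local2}, let $\cY_j$ be the analogue of $\cY(x_1)$ for particle $j$, and let $\cN(y)$ be the number of particles in $B_1(y)$. By Lemma~\ref{lem:static}, $|\cE|+|\Delta\cE|+\cN\le C\cY_j$ on $B_1(x_j)$. Outside $\Omega:=\bigcup_jB_1(x_j)$ we have $\cN=0$ and $\nabla\cdot\cE=-\rho$. As $\cE$ is a gradient, it follows that $\Delta\cE=0$ and $|\nabla\cE|^2\ge\rho^2/d$ there. For even $m$,
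\[
 0=\int\Delta|\cE|^{m+2}\ge(m+2)\int|\cE|^m\big(|\nabla\cE|^2+\cE\cdot\Delta\cE\big),
\]
and so $\int_{\Lambda\setminus\Omega}|\cE|^m\le C\int_\Omega|\cE|^{m+1}|\Delta\cE|$. Hence
\[
 \int\big(|\cE|^m+\cN^m\big)\di y\le C_m\sum_j\cY_j^{m+2}.
\]
Taking expectations and using translation invariance gives $\|\cE(y)\|_m+\|\cN(y)\|_m\le C_m$. The last claim follows by Minkowski's inequality from $\sum_j|\kappa(x_j)|\le C\int\cN(y')\sup_{B_1(y')}|\kappa|\,\di y'$.
\end{proof}

\begin{lemma}[Consequences]\label{lem:tools}
Let $\Phi$ be a fermionic vector in the domain of $H_N$, and let $y\in\Lambda$.
\begin{enumerate}
\item[(a)] We have $N\int\one_{B_1(y)}(x_1)\big(|\Phi|^2+|p_1\Phi|^2\big)\le C\|(\HH+1)\Phi\|^2$.
\item[(b)] If $w\in L^2$ is supported in $B_2(0)$, then
\[
 \int\sum_{i\ne j}\one_{B_1(y)}(x_i)\,|w(x_i-x_j)|\,|\Phi||\Psi|\le C\|w\|_{L^2}\|(\HH+1)\Phi\|.
\]
\item[(c)] Let $b$ be a one-particle operator such that $bf$ is supported in $D_{5R}(z)$ and $\|bf\|_{L^2(B_1(y'))}\le\varepsilon\|f\|_{H^1(B_3(y'))}$ for all $f$ and $y'$. Then $\|\dG(b)\Psi\|\le C\varepsilon R^2$.
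\item[(d)] If $\kappa$ is supported in $D_R$, then $\|\sum_j\kappa(x_j)-\rho\int\kappa\|_2\le CR^2\sup|\nabla\kappa|$.
\end{enumerate}
\end{lemma}

Part (c) applies, with $C\varepsilon$ in place of $\varepsilon$, to a first-order differential operator whose coefficients are bounded by $\varepsilon$ and supported in $D_{4R}(z)$. It still applies if this operator is composed with a translation by at most $\frac12$ and conjugated with up to two of the unitaries $u_s$, $|s|\le1$, or their translates.

\begin{proof}
We partition $\Lambda$ into cells of diameter at most $1$ and volume at least $c$.

(a) Let $\zeta:=\mu(\cdot-y)^2$ and $\cN_\zeta:=\sum_j\zeta(x_j)^2$. Test \eqref{eq:one} with $\zeta(x_1)\Phi$ and use \eqref{eq:IMS}. By the symmetry of $\Phi$ and $|\nabla\zeta|\le2\zeta$,
\[
 N\eva{\zeta(x_1)\Phi,\big(p_1^2+\cM(x_1)\big)\zeta(x_1)\Phi}\le C\|\cN_\zeta\Phi\|\,\|(\HH+1)\Phi\|.
\]
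Since $\int\zeta^2\le C$, the Cauchy--Schwarz inequality over the cells gives
\[
 \|\cN_\zeta\Phi\|^2\le CN\eva{\Phi,\zeta(x_1)^2\cM(x_1)\Phi}.
\]
Thus $\|\cN_\zeta\Phi\|\le C\|(\HH+1)\Phi\|$, and (a) follows.

(b) The integral is $N$ times its part with $i=1$. Fix $x_2,\dots,x_N$. By the H\"older and Sobolev inequalities in $x_1$, each $j$ contributes at most $C\|w\|_{L^2}\|\Phi\|_{H^1(B_1(y))}\|\Psi\|_{H^1(B_1(y))}$. The number of contributing $j$ is at most $C\cM(x_1)$, for any $x_1\in B_1(y)$. Attach this factor to $\Psi$, and apply the Cauchy--Schwarz inequality in the remaining variables. The claim follows from (a), \eqref{eq:local1} and translation invariance.

(c) Consider a cell $\mathsf c\subset B_1(y')$. In $\dG(\one_{\mathsf c}b)\Psi$ the $j$-th term vanishes unless $x_j\in\mathsf c$. The pointwise Cauchy--Schwarz inequality gives
\[
 \|\dG(\one_{\mathsf c}b)\Psi\|^2\le C\varepsilon^2N\int\one_{B_3(y')}(x_1)\cM(x_1)\big(|\Psi|^2+|p_1\Psi|^2\big)\le C\varepsilon^2.
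\]
Now sum over the at most $CR^2$ cells that meet $D_{5R}(z)$.

(d) The function in question equals $\sum_j(\kappa-\eta*\kappa)(x_j)-\int\nabla\kappa\cdot\cE$. Apply \eqref{eq:local2}.
\end{proof}

\section{Many-Body Error Estimates}\label{sec:errors}

\subsection{The Remainders}

\begin{lemma}\label{lem:remainder}
We have $\|(\HH+\omega)^{-1}\cR\Psi\|\le CM^{-2}$.
\end{lemma}

\begin{proof}
It suffices to bound $|\eva{\Phi,\cR_i\Psi}|$ by $CM^{-2}\|(\HH+1)\Phi\|$. We have
\[
 p\cdot(\nabla^2\theta)p-b_h=p\cdot\mathsf r,\qquad\mathsf r:=\big((1-\mathsf m)\nabla^2\theta+\mathsf m(\nabla^2\theta)(1-\mathsf m)\big)p.
\]
The function $\mathsf rf$ is supported in $D_{2R}$, and $\|\mathsf rf\|_{L^2}\le Ch\ell^{-2}\|f\|_{H^2(D_{2R})}$. By \eqref{eq:local1} and translation invariance, $N\|\mathsf r_1\Psi\|^2\le Ch^2\ell^{-4}R^2$. With Lemma~\ref{lem:tools}(a),
\[
 |\eva{\Phi,\cR_1\Psi}|=N|\eva{p_1\Phi,\mathsf r_1\Psi}|\le CM^2h\,\|(\HH+1)\Phi\|.
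\]

The summands of $\cR_2$ vanish unless $x_i\in D_{2R}$. They are bounded by $C\ell^{-2}w(x_i-x_j)$ with $w(x):=|x|^{2-d}\one(|x|\le2h)$, and $\|w\|_{L^2}\le Ch^{1/2}$. Lemma~\ref{lem:tools}(b) gives $|\eva{\Phi,\cR_2\Psi}|\le CM^2h^{1/2}\|(\HH+1)\Phi\|$.

Finally, \eqref{eq:local2} gives $\|\cR_3\Psi\|\le CR^2(\ell^{-4}+h^2\ell^{-2})$. We conclude by $h=M^{-8}$ and \eqref{eq:delta}.
\end{proof}

\subsection{The Stress}

The vector $\Sigma\Psi$ is not shown to be small. We prove instead that it has small excitation energy, and that $\Sigma$ almost commutes with the other operators in the problem.

We first record the structure of $\Sigma$. Let $(S_\xi f)(x):=f(x+\xi)$. Writing out the convolutions shows that $b_h$ is a superposition, of total weight at most $Ch^{-2}$, of operators
\begin{equation}\label{eq:S1}
 \tau S_\xi,\qquad|\xi|\le2h,
\end{equation}
where $\tau$ is an entry of $\nabla^2\theta$ translated by at most $h$. The operator $\Sigma_\pot$ is a sum of boundedly many functions
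\begin{equation}\label{eq:S2}
 F=R^{-2}\int_{D_{2R}}O_1(y)O_2(y)\,\di y,\qquad O_i(y)=\sum_j\kappa_i(y,x_j),
\end{equation}
whose kernels are real and satisfy
\begin{equation}\label{eq:S3}
 |\kappa_i(y,x)|\lesssim\mu(x-y),\qquad|\nabla_x\kappa_i(y,x)|\lesssim\mu(x-y)^2,\qquad\|O_i(y)\|_4\lesssim1.
\end{equation}
These bounds follow from \eqref{eq:kernel}, \eqref{eq:theta} and \eqref{eq:local2}, because $|\cE_h(y)-\cE(y)|\le Ch^{-2}\cN(y)$ by \eqref{eq:newton}. We also use
\begin{equation}\label{eq:log}
 \int_{D_{2R}}\mu(x-y)^2\,\di y\le C\min\{\log R,\ R^2\mu(x)^2\log R\}.
\end{equation}

\begin{lemma}[The stress is slow]\label{lem:slow}
We have $\|\Sigma\Psi\|\lesssim1$ and $\|\HH^{1/2}\Sigma\Psi\|\lesssim R^{-1}$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:tools}(c) and \eqref{eq:S3}. For the second, consider $F$ as in \eqref{eq:S2}. We have
\[
 |\nabla_jF|\lesssim R^{-2}\int_{D_{2R}}\mu(x_j-y)^2\big(|O_1(y)|+|O_2(y)|\big)\di y.
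\]
By \eqref{eq:IMS}, H\"older's inequality, \eqref{eq:local2} and \eqref{eq:log},
\[
 \|\HH^{1/2}F\Psi\|^2=\tfrac12\sum_j\eva{|\nabla_jF|^2}\lesssim R^{-4}\int_\Lambda\Big(\int_{D_{2R}}\mu(x-y)^2\,\di y\Big)^2\di x\lesssim R^{-2}.
\]

Next let $T:=\dG(\tau S_\xi)$ as in \eqref{eq:S1}. Since $\HH\ge0$ on fermionic vectors,
\[
 \|\HH^{1/2}T\Psi\|^2\le\|\HH^{1/2}T\Psi\|^2+\|\HH^{1/2}T^*\Psi\|^2=\eva{[T^*,[H_N,T]]}.
\]
The kinetic energy contributes the second quantization of a first-order operator with coefficients bounded by $C\ell^{-4}$. Its expectation is $\lesssim R^{-2}$ by Lemma~\ref{lem:tools}(c).

For the interaction, let $S_j$ translate $x_j$ by $\xi$, and let $\delta_j^\pm W$ be the increment of $W$ under $x_j\mapsto x_j\pm\xi$. A direct computation gives
\begin{align*}
 [T^*,[W,T]]={}&\sum_j\big(\tau(x_j)^2\delta_j^+W+\tau(x_j-\xi)^2\delta_j^-W\big)+\sum_{i\ne j}S_i^*\,\tau(x_i)\tau(x_j)\,I(x_i-x_j)\,S_j,\\
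 I(x):={}&g\big(2V(x)-V(x+\xi)-V(x-\xi)\big).
\end{align*}
By \eqref{eq:newton}, \eqref{eq:kernel} and Lemma~\ref{lem:static},
\[
 |\delta_1^\pm W|\le C\cY(x_1)+\sum_{j\ge2}w(x_1-x_j),\qquad|I|\le C\mu^2+w,
\]
where $w$ is supported in $B_{3/2}(0)$ and $\|w\|_{L^2}\le C$. In the double sum we use $2|S_i\Psi||S_j\Psi|\le|S_i\Psi|^2+|S_j\Psi|^2$ and undo the translations. Then Proposition~\ref{prop:local}, Lemma~\ref{lem:tools}(b) with $\Phi=\Psi$, and \eqref{eq:log} bound both sums in expectation by $C\ell^{-4}R^2\log R\lesssim R^{-2}$.
\end{proof}

\begin{lemma}[Commutators]\label{lem:comm}
Let $|s|\le1$, and let $A$ be a product of at most four creation or annihilation operators with normalized orbitals. Then
\[
 \|[\Sigma,A]\Psi\|+\|[\Sigma,U_s]\Psi\|+\Big\|\Big(U_s^*QU_s-Q+s\rho\int|v|^2\Big)\Psi\Big\|\lesssim R^{-1}.
\]
\end{lemma}

\begin{proof}
\emph{First term.} We have $\|[\Sigma_\kin,A]\|\le4\|b_h\|\lesssim R^{-2}$. For $F$ as in \eqref{eq:S2} we use
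\[
 [O_1O_2,A]=[O_1,A]O_2+[O_2,A]O_1+[O_1,[O_2,A]].
\]
A commutator with $O_i(y)$ multiplies one of the orbitals $f$ of $A$ by $\pm\kappa_i(y,\cdot)$. So \eqref{eq:S3} gives $\|[O_1O_2,A]\Psi\|\lesssim\sum_f\|\mu(\cdot-y)f\|_{L^2}$. By the Cauchy--Schwarz inequality and \eqref{eq:log},
\[
 R^{-2}\int_{D_{2R}}\|\mu(\cdot-y)f\|_{L^2}\,\di y\le CR^{-1}\sqrt{\log R}\lesssim R^{-1}.
\]

\emph{Second term.} It equals $\|(U_s^*\Sigma U_s-\Sigma)\Psi\|$. The flow moves only points of $D_R$, and by at most $C\ell^{-1}$. Hence
\[
 |O_i(y)\circ\varphi_{-s}-O_i(y)|\lesssim R^{-1}\sum_j\one_{D_R}(x_j)\mu(x_j-y)^2.
\]
The norm $\|\cdot\|_4$ of the right side is $\lesssim R^{-1}$ by \eqref{eq:local2} and \eqref{eq:log}. With \eqref{eq:S3} this gives $\|F\circ\varphi_{-s}-F\|_2\lesssim R^{-1}$. For the kinetic part,
\[
 u_s^*\tau S_\xi u_s-\tau S_\xi=\int_0^su_t^*\,i[\tau S_\xi,\mathsf j]\,u_t\,\di t.
\]
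The commutator is a first-order operator with coefficients bounded by $C\ell^{-3}$, composed with $S_\xi$. Lemma~\ref{lem:tools}(c) gives the bound $C\ell^{-3}R^2\lesssim R^{-1}$.

\emph{Third term.} The function $\theta\circ\varphi_{-s}-\theta+s|v|^2$ is supported in $D_R$ and bounded by $C\ell^{-4}$. Apply \eqref{eq:local2} to it, and Lemma~\ref{lem:tools}(d) to $\kappa=|v|^2$.
\end{proof}

\section{Analysis of the Leading-Order Term}\label{sec:leading}

Let $Q_*:=Q-\omega^{-2}\Sigma$. The next statement says that $Q_*$ and $J$ act on $\Psi$ like the position and velocity of an oscillator of frequency $\omega$ in its ground state.

\begin{proposition}[Plasmon vacuum]\label{prop:plasmon}
We have $\|(\omega Q_*+iJ)\Psi\|\le CM^{-2}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:motion},
\[
 (\omega Q_*+iJ)\Psi=(\HH+\omega)^{-1}\cR\Psi-\frac{\HH}{\omega(\HH+\omega)}\Sigma\Psi.
\]
The last term has norm at most $C\|\HH^{1/2}\Sigma\Psi\|$. Apply Lemmas~\ref{lem:remainder} and~\ref{lem:slow} and \eqref{eq:delta}.
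\end{proof}

\begin{proposition}[Effect of screening]\label{prop:screen}
Let $f_1,f_2$ be supported in $D_{\ell/2}$, let $\tilde f_1,\tilde f_2$ vanish on $D_R$, and let all four be normalized. Consider the three cases
\[
 (A,\Psi^\flat)=\big(a^*(f_1)a(\tilde f_1),\Psi\big),\quad\big(a^*(f_1),\Psi^-\big),\quad\big(a^*(f_1)a^*(f_2)a(\tilde f_1)a(\tilde f_2),\Psi\big).
\]
In each case there is a number $\lambda$, independent of the orbitals, such that
\begin{equation}\label{eq:screen}
 \big|\eva{\Psi,A\Psi^\flat}-\lambda\eva{\Psi,U_1A\Psi^\flat}\big|\le CM^{-2},\qquad0<\lambda\le CM^{-\omega/(8\pi\rp)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $n_A\in\{1,2\}$ be the number of creation operators in $A$. On the support of each orbital, $\theta$ is constant and $v$ vanishes. Therefore $[U_s,A]=0$ and $[Q,A]=n_A\theta_0A$.

We first show that
\begin{equation}\label{eq:flat}
 \big\|\big(\omega(Q_*+\epsilon)+iJ\big)\Psi^\flat\big\|\le CM^{-2}
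\end{equation}
for a number $\epsilon\in[0,C]$. For $\Psi^\flat=\Psi$ this is Proposition~\ref{prop:plasmon}, with $\epsilon=0$. For $\Psi^\flat=\Psi^-$, that proposition holds with $Q$ replaced by $Q+\epsilon$, where $\epsilon=|\Lambda|^{-1}\int\theta$, and with $\omega$ changed by $O(L^{-2})$. By Lemmas~\ref{lem:tools}(d) and~\ref{lem:slow} we have $\|(Q+\epsilon)\Psi^-\|+\|\Sigma\Psi^-\|\lesssim R$. So the change of $\omega$ causes an error $\lesssim R^{-1}$, and \eqref{eq:flat} follows.

Now let $Y(s):=\eva{\Psi,AU_s\Psi^\flat}$ for $s\in[0,1]$. We let the generator $J$ act half to the right and half to the left, and use \eqref{eq:flat} and Proposition~\ref{prop:plasmon}:
\begin{align*}
 Y'(s)&=\tfrac12\eva{\Psi,AU_s\,iJ\Psi^\flat}-\tfrac12\eva{iJ\Psi,AU_s\Psi^\flat}\\
 &=\tfrac\omega2\eva{\Psi,[Q_*,AU_s]\Psi^\flat}-\tfrac\omega2\epsilon\,Y(s)+O(M^{-2}).
\end{align*}
The commutator is
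\[
 [Q_*,AU_s]=n_A\theta_0AU_s+AU_s(U_s^*QU_s-Q)-\omega^{-2}\big([\Sigma,A]U_s+A[\Sigma,U_s]\big).
\]
We move $[\Sigma,A]$ onto $\Psi$, where it becomes $-[\Sigma,A^*]$. Lemma~\ref{lem:comm}, applied to $\Psi$ and to $\Psi^\flat$, then gives
\[
 Y'(s)=\chi(s)Y(s)+O(M^{-2}),\qquad\chi(s):=\tfrac\omega2\Big(n_A\theta_0-\epsilon-s\rho^\flat\!\int|v|^2\Big),
\]
where $\rho^\flat\le\rho$ is the density of $\Psi^\flat$. By \eqref{eq:theta}, $\chi(s)\ge\frac\omega2(1-s)\theta_0-C$. Hence $\int_0^s\chi\ge-C$ for all $s\in[0,1]$, and
\[
 \int_0^1\chi\ge\frac{\omega\theta_0}4-C=\frac{\omega}{8\pi\rp}\log M-C.
\]
Solving the differential equation gives $Y(0)=\lambda Y(1)+O(M^{-2})$ with $\lambda:=\exp(-\int_0^1\chi)$.
\end{proof}

We now fix $c_0:=\delta/(8\pi)$. Then
\begin{equation}\label{eq:alpha}
 M^{-\omega/(8\pi\rp)}+M^{-1}\le2R^{-\alpha}.
\end{equation}
Since $\|U_1A\|\le1$, the third case of Proposition~\ref{prop:screen} yields the following.

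\begin{corollary}[Decay of pair correlations]\label{cor:pair}
Let $\Psi$ be a normalized ground state of definite total momentum, and let $R_0\le R\le L/100$. If $f_1,f_2$ are supported in $D_1$, if $\tilde f_1,\tilde f_2$ vanish on $D_R$, and if all four are normalized, then
\[
 |\eva{\Psi,a^*(f_1)a^*(f_2)a(\tilde f_1)a(\tilde f_2)\Psi}|\le CR^{-\alpha}.
\]
\end{corollary}

\section{Conclusion of the Proof of Proposition~\ref{prop:main}}\label{sec:conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We may assume that $\|f\|_{H^1}=\|\tilde f\|_{L^2}=1$. Let $\Phi$ be either $a(\tilde f)\Psi$ or $\Psi^-$, so that $\|\Phi\|\le1$. We must bound $\eva{\Psi,a^*(f)\Phi}$.

\paragraph{Dressing:}
Choose a partition of unity on $D_R(z)$ consisting of at most $CM^2$ functions $\chi_c\ge0$. We take $\chi_c$ supported in $D_{\ell/2}(z_c)$, with $|z_c-z|\le2R$ and $|\nabla\chi_c|\le C$. The pieces $f_c:=\chi_cf$ satisfy
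\begin{equation}\label{eq:pieces}
 \sum_c\|f_c\|_{L^2}\le CM,\qquad\sum_{c,c'}|\eva{f_c,f_{c'}}|\le\|f\|_{L^2}^2\le1,\qquad\|f_c\|_{H^1}\le C.
\end{equation}
Let $U^c$, $u^c$, $J^c$ and $\mathsf j^c$ be the translates of $U_1$, $u_1$, $J$ and $\mathsf j$ to the centre $z_c$. Define the dressed creation operator
\[
 B:=\sum_cU^ca^*(f_c).
\]
The function $\tilde f$ vanishes on every $D_R(z_c)$. By translation invariance, Proposition~\ref{prop:screen} applies to each piece with the same $\lambda$. Summing over $c$ and using \eqref{eq:pieces}, we get
\begin{equation}\label{eq:dressed}
 |\eva{\Psi,a^*(f)\Phi}|\le\lambda\,|\eva{\Psi,B\Phi}|+CM^{-1}\le\lambda\,\|B^*\Psi\|+CM^{-1}.
\end{equation}

\paragraph{Pauli principle for the dressed operator:}
It remains to show that $\|B^*\Psi\|\le C$. We have $\|(u^c-1)f_{c'}\|_{L^2}\le\|\mathsf j^cf_{c'}\|_{L^2}\lesssim R^{-1}$. Hence the commutators of $U^c$ and $U^{c*}$ with $a(f_{c'})$ and $a^*(f_{c'})$ have operator norm $\lesssim R^{-1}$. Moreover,
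\[
 [U^c,U^{c'*}]=\int_0^1\!\!\int_0^1e^{i(1-s)J^c}e^{-i(1-t)J^{c'}}\,\dG\big([\mathsf j^c,\mathsf j^{c'}]\big)\,e^{-itJ^{c'}}e^{isJ^c}\,\di t\,\di s
\]
on $H^1$. The operator $[\mathsf j^c,\mathsf j^{c'}]$ is of first order, with coefficients bounded by $C\ell^{-3}$ and supported in $D_{3R}(z)$. Lemma~\ref{lem:tools}(c) gives $\|[U^c,U^{c'*}]\Psi\|\lesssim R^{-1}$.

In $BB^*$ and $B^*B$ we now move the unitaries to the right and bring them into the same order. There are at most $CM^4$ pairs $(c,c')$, so the total error is $\lesssim R^{-1}$. By the CAR, \eqref{eq:delta} and \eqref{eq:pieces},
\begin{align*}
 \|B^*\Psi\|^2\le\eva{BB^*+B^*B}&\le\sum_{c,c'}\big|\eva{\{a^*(f_c),a(f_{c'})\}\,U^cU^{c'*}}\big|+CM^{-2}\\
 &\le\sum_{c,c'}|\eva{f_c,f_{c'}}|+CM^{-2}\le C.
\end{align*}
Inserting this into \eqref{eq:dressed} and using \eqref{eq:screen} and \eqref{eq:alpha} gives $|\eva{\Psi,a^*(f)\Phi}|\le CR^{-\alpha}$. This proves both bounds in \eqref{eq:packets}.
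\end{proof}

\end{document}
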